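\documentclass[10pt]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Coro}{Corollary}[section]
\newtheorem{Rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Sf}{\mathcal{S}}
\newcommand{\hu}{{\widehat u}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\1}{\langle}
\newcommand{\2}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\sh}{\mathsf{t}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tor}{Tor}

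\begin{document}

\title{Global analytic Birkhoff coordinates for the periodic KP-II equation and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the KP-II equation on a two dimensional torus with arbitrary periods admits real analytic
Birkhoff coordinates on the whole of $H^s_{r,0}$ for any $s\ge 0$. Here $H^s_{r,0}$ is the Sobolev space of
real valued functions with mean zero in $x$. As an application we show that the solution with any initial datum in
$H^s_{r,0}$, $s\ge 0$, is almost periodic in time. In particular, its $H^s$ norm stays bounded. We also show
that cnoidal waves are nonlinearly orbitally stable under doubly periodic perturbations.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}
The subject of this paper is the Kadomtsev-Petviashvili II (KP-II) equation
\begin{equation}\label{eq:KP}
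\p_t u=-\p_x^3u+6u\,\p_xu-3\,\p_x^{-1}\p_y^2u
\end{equation}
for a real valued function $u$ on the torus $\T^2:=(\R/2\pi\Z)\times(\R/T\Z)$, where $T>0$ is arbitrary.
Let $\nu:=2\pi/T$, $\Gamma:=\Z\times\nu\Z$, and $\Gamma_+:=\{b=(b_1,b_2)\in\Gamma\,|\,b_1\ge1\}$, and write
$u=\sum_{b\in\Gamma}\hu(b)e^{i(b_1x+b_2y)}$. We use the phase spaces
\[
H^s_{r,0}:=\big\{u\in H^s(\T^2,\R)\,\big|\,\hu(b)=0\ \text{ if }\ b_1=0\big\},
\]
on which $\p_x^{-1}$ is bounded. Equation \eqref{eq:KP} goes back to \cite{KaPe} and describes long water waves with
weak transverse dependence. It has a Lax pair \cite{Dr} whose Lax operator is the heat operator
\begin{equation}\label{eq:L}
L:=\p_y-\p_x^2+u .
\end{equation}
It is a Hamiltonian system with symplectic form and Hamiltonian
\[
\Omega(v,w):=\1\p_x^{-1}v,w\2,\qquad
\HH(u):=\tfrac12\|\p_xu\|^2-\tfrac32\|\p_x^{-1}\p_yu\|^2+\1u^2,u\2,
\]
where $\1f,g\2$ is the mean value of $fg$ and $\|\cdot\|$ is the corresponding $L^2$ norm.
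Bourgain \cite{Bou} proved that the periodic KP-II equation is globally well-posed in $H^s$ for $s\ge0$, using
the conservation of the $L^2$ norm. The quadratic part of $\HH$ is indefinite, so that the
energy gives no control of derivatives of the solution.

G\'erard, Kappeler and Topalov \cite{GKT} proved that the Benjamin-Ono equation has an analytic Birkhoff normal form
near zero in Sobolev spaces of low regularity. This means that there are real analytic canonical coordinates
$\zeta_n$ in which the Hamiltonian depends on the actions $|\zeta_n|^2$ alone. In \cite{GKT3} they obtained the same result
on the whole phase space. The Korteweg-de Vries (KdV) equation \cite{KP-book} and the defocusing NLS equation
\cite{GK-book} are integrable in this strong sense as well. All these equations are posed in one space dimension.
To our knowledge, no such result is available for \eqref{eq:KP}, even near zero. We prove it for data of any size.

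Denote by $\h^s$ the space of complex sequences $(\zeta_b)_{b\in\Gamma_+}$ with
$\sum_b b_1|b|^{2s}|\zeta_b|^2<\infty$, viewed as a real Hilbert space.

\begin{Th}\label{th:Phi}
For any $T>0$ there exists a map $\Phi:H^0_{r,0}\to\h^0$, $u\mapsto(\zeta_b(u))_{b\in\Gamma_+}$, with the following properties.
\begin{itemize}
\item[(i)] For any $s\ge0$, $\Phi$ is a real analytic diffeomorphism of $H^s_{r,0}$ onto $\h^s$. One has $\Phi(0)=0$ and
$d_0\Phi(u)=(\hu(b)/\sqrt{b_1})_{b\in\Gamma_+}$.
\item[(ii)] $\Phi$ is canonical, $\Omega=-i\sum_b d\zeta_b\wedge d\overline\zeta_b$.
\item[(iii)] $|\zeta_b|^2=I_b$, where $I_b$ is the integral \eqref{eq:I_b} over a spectral gap of $L$. Moreover
\[
\|u\|^2=2\sum_{b\in\Gamma_+}b_1|\zeta_b(u)|^2,\qquad
\zeta_b\big(u(\cdot+z)\big)=e^{ib\cdot z}\zeta_b(u),\quad z\in\R^2 .
\]
\item[(iv)] $\HH\circ\Phi^{-1}$ is real analytic on $\h^1$ and depends only on the actions $(I_b)_{b\in\Gamma_+}$.
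\end{itemize}
\end{Th}

By Theorem \ref{th:Phi}, for any $u\in H^s_{r,0}$ the set
\[
\Tor(u):=\big\{v\in H^0_{r,0}\,\big|\,I_b(v)=I_b(u)\ \ \forall b\in\Gamma_+\big\}
\]
is a compact torus in $H^s_{r,0}$. We call $u$ a {\em finite gap potential} if only finitely many $I_b(u)$ are nonzero.
Such potentials are smooth and are dense in every $H^s_{r,0}$. Our second theorem describes the dynamics.

\begin{Th}\label{th:flow}
Let $T>0$ and $s\ge0$.
\begin{itemize}
\item[(i)] Equation \eqref{eq:KP} defines a global flow on the set of finite gap potentials. It has a unique continuous
extension $\R\times H^s_{r,0}\to H^s_{r,0}$, $(t,u)\mapsto\Sf^tu$, and
\begin{equation}\label{eq:linear}
\zeta_b(\Sf^tu)=e^{it\omega_b}\zeta_b(u),\qquad b\in\Gamma_+,
\end{equation}
with real frequencies $\omega_b$ that depend only on the actions of $u$. The trajectories solve \eqref{eq:KP} in the sense of
distributions. Any solution that is continuous in time with values in $H^3_{r,0}$ is a trajectory.
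\item[(ii)] For any $u\in H^s_{r,0}$ the map $\R\to H^s_{r,0}$, $t\mapsto\Sf^tu$, is almost periodic. In particular,
$\sup_{t\in\R}\|\Sf^tu\|_s<\infty$.
\item[(iii)] For any $u\in H^s_{r,0}$ and $\e>0$ there exists $\delta>0$ so that for any $v\in H^s_{r,0}$ with
$\|v-u\|_s<\delta$ and any $t\in\R$, the $H^s$ distance from $\Sf^tv$ to $\Tor(u)$ is less than $\e$.
\end{itemize}
\end{Th}

By a {\em cnoidal wave} we mean the profile $u(x)$ of a nonconstant $2\pi$-periodic traveling wave of the KdV equation
$\p_tu=-\p_x^3u+6u\p_xu$ with mean zero. Its minimal period can be any of the numbers $2\pi/n$, $n\ge1$.

\begin{Coro}\label{coro:cnoidal}
Let $u$ be a cnoidal wave, $T>0$, and $s\ge0$. For any $\e>0$ there exists $\delta>0$ so that for any $v\in H^s_{r,0}$
with $\|v-u\|_s<\delta$,
\[
\sup_{t\in\R}\ \inf_{x_0\in\R}\big\|\Sf^tv-u(\cdot+x_0)\big\|_s\le\e .
\]
\end{Coro}

\begin{Rem}
By density, $\Sf^t$ coincides with the flow of \cite{Bou}. The new assertion in Theorem \ref{th:flow}(i) is
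\eqref{eq:linear}. The results of \cite{Bou} are not used in the proofs.
\end{Rem}

\begin{Rem}
An arbitrary period in $x$ is reduced to $2\pi$ by scaling. Solutions whose mean in $x$ is a constant $c$ are
of the form $c+u(x+6ct,y,t)$ with $u$ as above. We make no claim for $s<0$.
\end{Rem}

\medskip

\noindent{\em Ideas of the proofs.}
In \cite{GKT} the Birkhoff coordinates are given by a formula in terms of normalized eigenfunctions, and the
difficulty is to control the normalization. For the KdV equation the angles are sums of Abelian integrals on a
hyperelliptic curve. The spectral curve of $L$ has in general infinite genus and is not hyperelliptic. We
use no formula for the angles and derive everything from the actions. Three facts about them are needed.
\begin{itemize}
\item[(a)] Each $I_b$ is well defined, real analytic, and weakly continuous on $H^0_{r,0}$ (Section \ref{sec:actions}).
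The point is that the Floquet multipliers of $L$ can collide only in pairs and only along certain lines. For smooth
potentials this follows from Sturm theory. The minimum principle carries it over to $L^2$ potentials.
\item[(b)] If $X_b$ is the Hamiltonian vector field of $I_b$, then $\sum_b\theta_bX_b$ is an analytic vector field on
$H^0_{r,0}$ for any bounded real sequence $\theta$ (Section \ref{sec:estimates}).
We expand the resolvent in lattice paths and observe that only paths through both $0$ and $b$ contribute to $X_b$.
\item[(c)] The flows of the $X_b$ commute and are $2\pi$-periodic (Section \ref{sec:periodic}). The periodicity comes from an
operator Riccati equation that can be solved in closed form.
\end{itemize}
These facts give a symplectic action of the compact group $(\R/2\pi\Z)^{\Gamma_+}$. We average the radial vector field
$u\mapsto u$ over this action and obtain an invariant field $Z(u)=u+O(u^2)$. The Birkhoff map near zero is the map that
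linearizes $Z$ (Section \ref{sec:local}). The flow of $Z$ multiplies all actions by the same factor. It is therefore
complete, and it transports the local normal form to the whole phase space (Section \ref{sec:proofs}).
The case $s>0$ follows from translation symmetry (Appendix \ref{app:regularity}).

\medskip

\noindent{\em Related work.}
The spectral theory of \eqref{eq:L} for regular periodic potentials is due to Krichever \cite{Kr}, who described the spectral
curve and its real ovals and proved approximation by finite gap potentials. Feldman, Kn\"orrer and Trubowitz \cite{FKT}
expressed real analytic periodic solutions of \eqref{eq:KP} by theta functions of infinite genus and deduced their almost
periodicity in time. These are the results closest to ours. They do not provide canonical coordinates on a Sobolev space.
For action-angle variables on finite gap manifolds see \cite{KrPh}.
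Haragus, Li and Pelinovsky \cite{HLP} proved that cnoidal waves are linearly stable under doubly periodic perturbations.
For the line soliton, nonlinear stability under transversally periodic perturbations is due to Mizumachi and
Tzvetkov \cite{MT}. In one dimension, the analogue of Theorem \ref{th:flow} for the Benjamin-Ono equation is contained in
\cite{GK,GKT1}; see \cite{Bad} for the Calogero-Sutherland derivative NLS equation.

Several of our tools have precedents. Action integrals over gaps go back to \cite{FM}. The numbers $I_b$ are proportional to the areas of
the holes in the amoeba of the spectral curve, and such areas parametrize algebraic Harnack curves \cite{KO}.
The kernel in Section \ref{sec:periodic} is a Cauchy-Baker-Akhiezer kernel in the sense of \cite{GO}.
Compactness is deduced from a trace formula as in \cite{KP-book,GK}. Vey's theorem \cite{Vey} was related to torus actions by
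Zung \cite{Zung}, and averaging over an infinite dimensional torus appears in \cite{KM,KuPe}. Our passage from a
local to a global normal form is an infinite dimensional counterpart of a theorem of Karshon and Ziltener \cite{KZ} on
Hamiltonian actions with proper momentum maps.

\medskip

\noindent{\em Notation.}
We set $\|u\|_s^2:=\sum_b(1+|b|^2)^s|\hu(b)|^2$, $E:=H^0_{r,0}$, and denote by $E_c$ the complexification of $E$.
The pairing $\1\cdot,\cdot\2$ is bilinear. The Hamiltonian vector field of $F$ is defined by $\Omega(X_F,\cdot)=dF$, so that
$X_\HH$ is the right hand side of \eqref{eq:KP}. For $b\in\Gamma_+$ we always write $n:=b_1$, and for $k\in\C$ we write
$k=\xi+i\eta$. A sequence indexed by $\Gamma$ is identified with the corresponding Fourier multiplier.
Contours are oriented counterclockwise. Constants may depend on $T$. We use freely that a pointwise limit of
uniformly bounded analytic maps is analytic, and that a locally bounded map into a Hilbert space with analytic
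coordinates is analytic (cf. \cite[Appendix A]{KP-book}).

\section{The Lax operator}\label{sec:Lax}
For $u\in E_c$ and $k\in\C$ consider on $L^2(\T^2,\C)$ the operator
\[
L_k(u):=\p_y-(\p_x+ik)^2+u
\]
with domain $\W:=\{f\,|\,(1+c_1^2+|c_2|)\widehat f(c)\in\ell^2(\Gamma)\}$. The reciprocal of this weight is in $\ell^2$.
Hence the elements of $\W$ have absolutely convergent Fourier series, and $\W$ is an algebra.
The operator $L_k(0)$ is the multiplier
\[
p_c(k):=ic_2+(c_1+k)^2,\qquad c\in\Gamma .
\]
For $\lambda\in\C$ put
\[
w_c\equiv w_c(k,\lambda):=\frac1{1+|p_c(k)-\lambda|},\qquad \sigma:=\re\lambda+\eta^2 .
\]

\begin{Lem}\label{lem:w}
One has $\sum_cw_c^{7/4}\le C$ for all $k,\lambda$, and $\sum_cw_c^2\to0$ as $\sigma\to-\infty$. For any $a\in\Gamma$ with
$a_1\ne0$, one has $\sum_cw_cw_{c+a}\to0$ as $|\eta|+|\sigma|\to\infty$.
\end{Lem}

\begin{proof}
For fixed $c_1$, the real part of $p_c-\lambda$ is $(c_1+\xi)^2-\sigma$ and its imaginary part runs through a progression of
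step $\nu$. Thus
\[
\sum_{c_2}w_c^{7/4}\le C\big(1+|(c_1+\xi)^2-\sigma|\big)^{-3/4}.
\]
With $\sigma_\pm:=\max(\pm\sigma,0)$ one has $|(c_1+\xi)^2-\sigma|\ge(|c_1+\xi|-\sqrt{\sigma_+})^2+\sigma_-$.
This gives the first two claims.

Next, $p_{c+a}-p_c=ia_2+a_1^2+2a_1(c_1+k)$. If both $|p_c-\lambda|$ and $|p_{c+a}-\lambda|$ stay bounded, then so does
$c_1+k$, and hence so do $\eta$ and $\sigma$. Therefore $\sup_c\min(w_c,w_{c+a})\to0$ as $|\eta|+|\sigma|\to\infty$.
It remains to note that $w_cw_{c+a}\le\min(w_c,w_{c+a})^{1/4}\big(w_c^{7/4}+w_{c+a}^{7/4}\big)$.
\end{proof}

The Hilbert-Schmidt norms of the operators $uw$ and $w^{1/2}uw^{1/2}$ are given by
\begin{equation}\label{eq:HS}
\|uw\|_{HS}^2=\|u\|^2\sum_cw_c^2,\qquad
\|w^{1/2}uw^{1/2}\|_{HS}^2=\sum_a|\hu(a)|^2\sum_cw_cw_{c+a}.
\end{equation}
The second one is at most $C\|u\|^2$. Since $\hu(a)=0$ for $a_1=0$, it tends to zero for fixed $u$ as $|\eta|+|\sigma|\to\infty$.
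Hence for any $u_0\in E_c$ and $\e>0$ there exist a ball $U\subseteq E_c$ centered at $u_0$ and $N\ge0$ so that
\begin{equation}\label{eq:small}
\|w^{1/2}uw^{1/2}\|_{HS}\le\e\qquad\text{for }\ u\in U,\quad|\eta|+|\sigma|\ge N .
\end{equation}
For $u_0=0$ one can take $N=0$.

Multiplication by $e^{i\nu y}$ conjugates $L_k(u)$ to $L_k(u)+i\nu$, and multiplication by $e^{ix}$ conjugates it to $L_{k+1}(u)$.
Thus the spectrum can be regarded as a subset of $\C/i\nu\Z$ and is $1$-periodic in $k$.

\begin{Prop}\label{prop:spec}
The operator $L_k(u)$ has a compact resolvent. Its eigenvalues in $\C/i\nu\Z$, repeated with algebraic multiplicity, form a
sequence $(\lambda_j)_{j\ge1}$ whose real parts $\tau_j\equiv\tau_j(k,u)$ satisfy $\tau_1\le\tau_2\le\dots\to\infty$.
\begin{itemize}
\item[(i)] If $k_l\to k$ and $u_l\rightharpoonup u$ weakly in $E_c$, then $L_{k_l}(u_l)\to L_k(u)$ in the norm resolvent
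sense and $\tau_j(k_l,u_l)\to\tau_j(k,u)$ for any $j$.
\item[(ii)] For any $u_0\in E_c$ and $0<\delta<1/8$ there exist a ball $U$ centered at $u_0$ and $N\ge0$ so that the following
holds for $u\in U$ and $0\le t\le1$. Any eigenvalue $\lambda\in\C$ of $L_k(tu)$ with $|\eta|+|\sigma|\ge N$ is at distance less than
$\delta$ from one of the points $p_c(k)$, and
\[
|\tau_j(k,tu)-\tau_j(k,0)|\le4\delta\qquad\text{if }\ |\eta|+j\ge N .
\]
For $u_0=0$ one can take $N=0$.
\end{itemize}
\end{Prop}

\begin{proof}
Let $R:=(L_k(0)-\lambda)^{-1}$. By \eqref{eq:HS} and Lemma \ref{lem:w}, the operators $uR$ and $R^{1/2}uR^{1/2}$ have norm at most
$1/2$ when $\sigma$ is below a constant that depends only on a bound for $\|u\|$. For such $\lambda$,
\[
(L_k(u)-\lambda)^{-1}=R(1+uR)^{-1}=R^{1/2}\big(1+R^{1/2}uR^{1/2}\big)^{-1}R^{1/2}
\]
is compact. For fixed $k,\lambda$ one has $\sum_cw_cw_{c+a}\to0$ as $|a|\to\infty$. So by \eqref{eq:HS},
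$u\mapsto w^{1/2}uw^{1/2}$ turns weak convergence into norm convergence. This gives the norm resolvent convergence in (i).
Consequently, the number of eigenvalues in $\C/i\nu\Z$ to the left of a vertical line that contains no spectrum is finite and is
stable under the convergence in (i).

If $\lambda$ is at distance at least $\delta$ from all $p_c(k)$, then $|R_c|\le(1+1/\delta)w_c$. Hence the first claim in (ii) follows
from \eqref{eq:small}. For $u=0$ the numbers $\tau_j+\eta^2$ are the numbers $(c_1+\xi)^2$, $c_1\in\Z$, in increasing order. Thus
\[
\tau_j(k,0)+\eta^2\ge(j-1)^2/4,\qquad\tau_{j+2}(k,0)-\tau_j(k,0)\ge1 .
\]
In particular, there are vertical lines arbitrarily far to the right that contain no spectrum of $L_k(tu)$ for $0\le t\le1$.
It follows that there are infinitely many $\lambda_j$ and that $\tau_j$ is continuous as stated in (i).
Finally, the components of the $\delta$-neighborhood of $\{\tau_j(k,0)\,|\,j\ge1\}$ have length at most $4\delta$. If $|\eta|+j$ is large,
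then $\tau_j(k,tu)$ cannot leave its component as $t$ varies. This proves (ii) after enlarging $N$.
\end{proof}

For $b\in\Gamma_+$ one has
\[
p_b(k)-p_0(k)=2n(k-z_b),\qquad z_b:=-\frac n2+i\eta_b,\quad\eta_b:=-\frac{b_2}{2n}.
\]
Put $r:=\min(1,\nu)/16$ and introduce the disk, the annulus, and the circle
\begin{gather*}
D_b:=\{k\,|\,n|k-z_b|\le2r\},\qquad A_b:=\{k\,|\,r/2<n|k-z_b|<2r\},\\
\gamma_b:=\{k\,|\,n|k-z_b|=r\}.
\end{gather*}
Furthermore, let
\begin{equation}\label{eq:q}
q^b_c:=p_c(z_b)-p_0(z_b)=c_1(c_1-n)+i\Big(c_2-\frac{c_1b_2}n\Big).
\end{equation}
Then $p_c(k)-p_0(k)=q^b_c+2c_1(k-z_b)$. For $c\notin\{0,b\}$ one has $|q^b_c|\ge|c_1|$ if $c_1\notin\{0,n\}$ and $|q^b_c|\ge\nu$
otherwise. Hence
\begin{equation}\label{eq:sep}
|p_c(k)-p_0(k)|\ge\tfrac34|q^b_c|\ge12r,\qquad k\in D_b,\quad c\notin\{0,b\}.
\end{equation}

\begin{Lem}\label{lem:local}
For any $u_0\in E_c$ there exist a ball $U$ centered at $u_0$ and a finite set $\mathcal F\subseteq\Gamma_+$, which is empty if
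$u_0=0$, so that the following holds for $b\notin\mathcal F$, $u\in U$, and $0\le t\le1$.
For $k\in D_b$ the operator $L_k(tu)$ has exactly two eigenvalues in $\{|\lambda-k^2|<5r\}$. They represent $\lambda_n$ and
$\lambda_{n+1}$, and their distance is less than $\nu/2$. For $k\in A_b$, one of them is within $r/8$ of $p_0(k)=k^2$ and the other is
within $r/8$ of $p_b(k)$.
\end{Lem}

\begin{proof}
We use Proposition \ref{prop:spec}(ii) with $\delta=r/8$. It applies to all but finitely many $b$, because
$\sigma=\xi^2+O(1)$ in the region considered and $n+|\eta_b|\to\infty$ as $|b|\to\infty$. By \eqref{eq:sep}, the circle
$|\lambda-k^2|=5r$ contains no spectrum for $0\le t\le1$. The same holds for the circle $|\lambda-k^2|=r/2$ if $k\in A_b$.
This gives the number and the location of the eigenvalues. Their distance is at most $4r+2\delta<\nu/2$.

For $c_1\notin\{0,n\}$ the number $\re(p_c-p_0)$ has modulus at least $3/4$, and it is negative precisely when $0<c_1<n$.
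Hence $\tau_{n+2}(k,tu)>\re k^2+5r$ and, if $n\ge2$, $\tau_{n-1}(k,tu)<\re k^2-5r$. So the two eigenvalues have the indices
$n$ and $n+1$.
\end{proof}

\section{The actions and their analytic extension}\label{sec:actions}
In this section $u$ is real valued unless stated otherwise. Complex conjugation transforms $L_k(u)$ into $L_{-\overline k}(u)$.
Hence $\tau_j(\xi+i\eta,u)$ is even and $1$-periodic in $\xi$. We set
\[
\mu_j:=e^{-T\lambda_j},\qquad g_n:=\tau_{n+1}-\tau_n\ge0 .
\]

\begin{Prop}\label{prop:separation}
For any $u\in E$ and $n\ge1$ one has $g_n(k,u)>0$ whenever $\re k\notin\frac n2+\Z$.
\end{Prop}

We use the following theorem of Angenent and Fiedler \cite[Section 2]{AF}. Consider a parabolic equation
$\p_yf=\p_x^2f+\alpha\,\p_xf+\beta f$ on a circle, with smooth real coefficients that are periodic in $y$. List the nonzero eigenvalues of its
period map with algebraic multiplicity, $|m_0|\ge|m_1|\ge\cdots$. Then $|m_{2l}|>|m_{2l+1}|$ for any $l\ge0$. Let $V_0$ be the real
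eigenspace of $m_0$ and, for $l\ge1$, let $V_l$ be the two dimensional real generalized eigenspace of $\{m_{2l-1},m_{2l}\}$.
Then any nonzero function in $V_l$ has exactly $2l$ zeros, and they are simple.

\begin{proof}[Proof of Proposition \ref{prop:separation}]
{\em Step 1: smooth potentials.} Let $M(k)$ be the period map of $\p_yf=(\p_x+ik)^2f-uf$ on $\R/2\pi\Z$. It is compact and entire in $k$.
By Floquet's theorem, restriction to $y=0$ identifies the generalized eigenspace of $L_k(u)$ at $\lambda$ with that of $M(k)$ at
$e^{-T\lambda}$. So the nonzero eigenvalues of $M(k)$ are the $\mu_j$.

Fix $\eta\in\R$ and an integer $q\ge1$. We apply the quoted theorem to $\p_yf=(\p_x-\eta)^2f-uf$ on $\R/2\pi q\Z$.
The period map of this equation is the direct sum of the operators $M(\xi+i\eta)$, $\xi\in q^{-1}\Z/\Z$, acting on the functions with
$f(x+2\pi)=e^{2\pi i\xi}f(x)$. Each space $V_l\otimes\C$ splits accordingly.
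Let $f\ne0$ be an element of $V_l\otimes\C$ with quasi-momentum $\xi$.
If $2\xi\in\Z$, then $\re f$ and $\im f$ are $2\pi$-periodic or antiperiodic, so $2l/q\in\Z$.
If $2\xi\notin\Z$, then $f$ and $\overline f$ form a basis of $V_l\otimes\C$, and $\re(cf)$ has $2l$ simple zeros for any
$c\in\C\setminus\{0\}$. Hence $f$ does not vanish, its argument is strictly monotone, and its winding number is $\pm l$.
This gives $l/q\in\pm\xi+\Z$.

It follows that for $\xi\in q^{-1}\Z$ with $2\xi\notin\Z$, the eigenvalues of $M(\xi+i\eta)$ correspond bijectively to the spaces $V_l$ with
$l/q\in\pm\xi+\Z$. If $(j-1)/2<\xi<j/2$, then $\xi$ is the $j$th positive element of $\pm\xi+\Z$, so $\mu_j(\xi+i\eta)$ belongs to
$V_{q\xi}$. Thus $\tau_j(\xi+i\eta)$ is strictly increasing along these values of $\xi$. Since $q$ is arbitrary and $\tau_j$ is continuous,
$\tau_j(\cdot+i\eta)$ is strictly increasing on $[(j-1)/2,j/2]$. Dropping $\eta$ from the notation, we get for $0<\e\le1/2$
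\[
\tau_n(\tfrac n2-\e)<\tau_n(\tfrac n2)\le\tau_{n+1}(\tfrac n2)<\tau_{n+1}(\tfrac n2+\e).
\]
As all $\tau_j$ are symmetric about $n/2$ and $1$-periodic, the claim holds for smooth $u$.

{\em Step 2: general potentials.} Let $S$ be the strip $n/2<\re k<n/2+1$. For smooth $u$ put $s_j:=\tau_1+\dots+\tau_j$ and $s_0:=0$.
The number $e^{-Ts_j}$ is the spectral radius of the $j$th exterior power of $M(k)$. The logarithm of the spectral radius of an analytic
family of bounded operators is subharmonic \cite{Ves}, so $s_j$ is superharmonic. By Step 1 the product $\mu_1\cdots\mu_n$ is analytic
on $S$, so $s_n$ is harmonic there. Hence
\[
g_n=s_{n+1}+s_{n-1}-2s_n
\]
is superharmonic on $S$. By Proposition \ref{prop:spec}(i) this property passes to any $u\in E$.
On the middle line of $S$ one has $g_n(k,0)=n$. Thus, by Proposition \ref{prop:spec}(ii), $g_n(\cdot,u)$ does not vanish identically on $S$.
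The minimum principle now gives $g_n>0$ on $S$.
\end{proof}

Let $\ell_n$ be the line $\re k=-n/2$, which we identify with $\R$ by means of $\eta$. By Proposition \ref{prop:separation},
the pair $\{\lambda_n,\lambda_{n+1}\}$ is separated from the remaining eigenvalues along $\ell_n$. Hence $\mu_n+\mu_{n+1}$ and
$\mu_n\mu_{n+1}$ are analytic in a neighborhood of $\ell_n\times E$ in $\C\times E_c$. They are real on $\ell_n\times E$, since
$-\overline k=k+n$ there. The product never vanishes and is positive for $u=0$, so it is positive on $\ell_n\times E$.
We define the {\em discriminant}
\[
\Delta_n:=\frac{\mu_n+\mu_{n+1}}{2\sqrt{\mu_n\mu_{n+1}}} .
\]
For $u=0$ it equals $\cos(Tn\eta)$ on $\ell_n$. Note that $\Delta_n\in[-1,1]$ if and only if $g_n=0$.
By Proposition \ref{prop:separation}, for real $u$ and $k$ near $\ell_n$ this can happen only on $\ell_n$.
The local form of an analytic function at a critical point then shows that
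\begin{equation}\label{eq:noncritical}
\p_\eta\Delta_n\ne0\quad\text{at any point of $\ell_n$ where }|\Delta_n|<1 .
\end{equation}

In particular, the zeros of $\Delta_n(\cdot,tu)$ on $\ell_n$ are simple and move continuously with $t\in[0,1]$. At such a zero,
$\lambda_{n+1}-\lambda_n\equiv i\nu/2$. By Lemma \ref{lem:local} the zeros avoid $D_b$ when $|b_2|$ is large, so they cannot
escape to infinity. Thus continuation in $t$ matches them bijectively with the zeros of $\cos(Tn\eta)$.
Let $J_b(u)\subseteq\ell_n$ be the open interval between two consecutive zeros that corresponds, for $t=0$, to the interval containing $\eta_b$.
By \eqref{eq:noncritical}, the {\em gap}
\[
G_b(u):=\big\{\eta\in J_b(u)\,\big|\,|\Delta_n|\ge1\big\}
\]
is a nonempty compact interval, possibly a point. On $G_b$ the multipliers $\mu_n,\mu_{n+1}$ are real and have the same sign.
On $J_b\setminus G_b$ they are distinct and $g_n=0$. We define the {\em actions}
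\begin{equation}\label{eq:I_b}
I_b(u):=\frac1\pi\int_{G_b(u)}g_n\big(-\tfrac n2+i\eta,u\big)\,d\eta\ \ge0,\qquad b\in\Gamma_+ .
\end{equation}
They are invariant under translations of $u$.

For a simple eigenvalue $\lambda(k,u)$ of $L_k(u)$ let $\phi_k\in\W$ be an eigenfunction, and let $\phi_k^*\in\W$ be the eigenfunction of the
transposed operator with $\1\phi_k,\phi_k^*\2=1$. The function $\rho_k:=\phi_k\phi_k^*\in\W$ depends analytically on $(k,u)$, and
the derivative of $\lambda$ with respect to $u$ in the direction $v$ is $\1\rho_k,v\2$.

\begin{Prop}\label{prop:actions}
\begin{itemize}
\item[(i)] For any $b\in\Gamma_+$, the function $I_b:E\to\R$ is weakly sequentially continuous and real analytic.
Its Hamiltonian vector field $X_b:E\to E$ is real analytic.
\item[(ii)] Let $u_0\in E$ and let $U$ and $\mathcal F$ be as in Lemma \ref{lem:local}. For $b\notin\mathcal F$, analytic extensions of
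$I_b$ and $X_b$ to $U$ are given by
\begin{equation}\label{eq:contour}
I_b=-\frac1{\pi i}\oint_{\gamma_b}\lambda(k,u)\,dk,\qquad X_b=-\frac1{\pi i}\oint_{\gamma_b}\p_x\rho_k\,dk,
\end{equation}
where $\lambda(k,u)$, $k\in A_b$, is the eigenvalue within $r/8$ of $k^2$.
\item[(iii)] Near zero, $I_b(u)=I_b^0(u)+O(\|u\|^3)$ with $I_b^0(u):=|\hu(b)|^2/b_1$.
\end{itemize}
\end{Prop}

\begin{proof}
Let $u_l\rightharpoonup u$ and let $\alpha(t)$, $0\le t\le1$, be the left or the right endpoint of $J_b(tu)$. For small $\e>0$,
$\Delta_n(\cdot,tu)$ does not vanish at $\alpha(t)\pm\e$ for any $t$. By Proposition \ref{prop:spec}(i) the same is true for
$\Delta_n(\cdot,tu_l)$ when $l$ is large. Hence the corresponding endpoint of $J_b(tu_l)$ stays within $\e$ of $\alpha(t)$.
Since $G_b$ can be replaced by $J_b$ in \eqref{eq:I_b}, we obtain $I_b(u_l)\to I_b(u)$.

Now fix $u_0\in E$. Along $G_b(u_0)$ choose representatives of $\lambda_n,\lambda_{n+1}$ with the same constant imaginary part.
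Extend this choice by continuity to $k$ in a thin closed rectangle $D$ around $G_b(u_0)$ and to $u$ near $u_0$.
For real $u$ near $u_0$, the segment $D\cap\ell_n$ lies in $J_b(u)$ and contains $G_b(u)$ in its interior. For such $u$ define
\begin{equation}\label{eq:branch}
\lambda(k,u):=\lambda_n\quad\text{to the right of }\ell_n,\qquad\lambda(k,u):=\lambda_{n+1}\quad\text{to the left of }\ell_n .
\end{equation}
This is a simple eigenvalue and is analytic in $k$, by Proposition \ref{prop:separation}. Near a point of $(D\cap\ell_n)\setminus G_b(u)$
the pair consists of two distinct analytic branches. The real part of their difference vanishes on $\ell_n$, so it is odd under the reflection in
$\ell_n$. Hence \eqref{eq:branch} extends analytically to $D\setminus G_b(u)$. Shrinking $\p D$ to the gap, we find
\begin{equation}\label{eq:collapse}
\oint_{\p D}\lambda(k,u)\,dk=i\int_{G_b(u)}(\tau_n-\tau_{n+1})\,d\eta=-\pi i\,I_b(u).
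\end{equation}
On $\p D$ the eigenvalue $\lambda(k,u_0)$ is simple. So the left hand side extends analytically to complex $u$ near $u_0$, and so does
$X_b=-\frac1{\pi i}\oint_{\p D}\p_x\rho_k\,dk$. This proves (i).

Let $b\notin\mathcal F$ and let $u\in U$ be real. We use the representatives given by Lemma \ref{lem:local}.
Since $\Delta_n(\cdot,tu)$ has no zeros on $D_b\cap\ell_n$, this segment lies in $J_b(u)$. On $A_b$ the difference of the two
eigenvalues is within $r/4$ of $2n(k-z_b)$. Therefore its imaginary part is not in $\nu\Z$ on $A_b\cap\ell_n$, and $G_b(u)$ does not meet $A_b$.
Moreover, the square of the difference is analytic on $D_b$ and has winding number two along $\gamma_b$. So it has a zero inside $\gamma_b$.
By Proposition \ref{prop:separation} this zero is on $\ell_n$, and thus in $G_b(u)$. We conclude that $\gamma_b$ encloses $G_b(u)$, so that
\eqref{eq:collapse} holds with $\gamma_b$ in place of $\p D$. At $k=z_b+r/n$, and hence on all of $A_b$, the branch \eqref{eq:branch} is the
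eigenvalue near $k^2$. This proves (ii).

For (iii), note that on $\gamma_b$
\[
\lambda(k,u)=k^2-\sum_{c\ne0}\frac{\hu(c)\hu(-c)}{p_c(k)-p_0(k)}+O(\|u\|^3).
\]
By \eqref{eq:sep}, only the term $c=b$ has a pole inside $\gamma_b$. Its residue gives the claim.
\end{proof}

\section{Uniform estimates for the action vector fields}\label{sec:estimates}
The purpose of this section is to control all the fields $X_b$ at once.

\begin{Prop}\label{prop:main}
Any $u_0\in E$ is the center of a ball $U\subseteq E_c$ to which all $I_b$ and $X_b$ extend analytically, with
\[
\sup_{u\in U}\ \sum_{b\in\Gamma_+}b_1|I_b(u)|<\infty,\qquad
\sup_{u\in U}\ \sum_{a\in\Gamma}\Big(\sum_{b\in\Gamma_+}\big|\widehat{X_b(u)}(a)\big|\Big)^2<\infty .
\]
\end{Prop}

We begin with a counting lemma. Let $w^b_c:=(1+|q^b_c|)^{-1}=w_c(z_b,z_b^2)$.

\begin{Lem}\label{lem:count}
There exists $C>0$ so that for any $a\in\Gamma$,
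\[
\Sigma(a):=\sum_{b\in\Gamma_+}\sum_{c\in\Gamma}\frac{a_1^2}{b_1^2}\,\big(w^b_c\,w^b_{c+a}\big)^2\le C .
\]
\end{Lem}

\begin{proof}
We may assume that $a_1\ne0$. Fix $n=b_1$ and $j:=c_1$, and put
\[
l:=j+a_1,\quad\alpha:=1+|j(j-n)|,\quad\beta:=1+|l(l-n)|,\quad d:=a_2-a_1b_2/n .
\]
Since $\alpha,\beta\ge1$, the sum over $c_2$ can be compared with an integral. By \eqref{eq:q},
\[
\sum_{c_2}\big(w^b_cw^b_{c+a}\big)^2\le C\int_\R\frac{dt}{(\alpha^2+t^2)(\beta^2+(t+d)^2)}
=\frac{C\pi}{\alpha\beta}\,\frac{\alpha+\beta}{(\alpha+\beta)^2+d^2}.
\]
As $b_2$ varies, $d$ runs through a progression of step $\nu|a_1|/n$. Hence the sum of the last fraction over $b_2$ is at most
$(\alpha+\beta)^{-1}+\pi n/(\nu|a_1|)$. This is bounded by $Cn/|a_1|$, because $\alpha\ge|j|/n$ and $\beta\ge|l|/n$. Therefore
\[
\Sigma(a)\le C\sum_{n\ge1}\sum_{j\in\Z}\frac{|a_1|}{n\,\alpha\beta}.
\]
By the Cauchy-Schwarz inequality,
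\begin{equation}\label{eq:elementary}
\sum_{m\ne0,-m'}\frac1{|m|\,|m+m'|}\le\frac{\pi^2}3,\qquad m'\in\Z .
\end{equation}
If $j$ or $l$ belongs to $\{0,n\}$, then $\alpha\beta=1+|a_1|\,|n\pm a_1|$. By \eqref{eq:elementary}, each of these four cases contributes at
most $1+\pi^2/3$. In the remaining terms we use $|a_1|\le|j|+|l|$ to get
\[
\frac{|a_1|}{n\,\alpha\beta}\le\frac1{|j-n|\,|l-n|}\Big(\frac1{n|j|}+\frac1{n|l|}\Big).
\]
We sum first over $n$, keeping $j-n$ fixed, and then over $j-n$. Both sums are bounded by \eqref{eq:elementary}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By Proposition \ref{prop:actions}(i) we may discard finitely many $b$, so we use \eqref{eq:contour}. Consider the points $(k,\lambda)$ with
\begin{equation}\label{eq:torus}
k\in\gamma_b,\qquad\lambda=k^2+z,\qquad|z|=r/2 .
\end{equation}
By \eqref{eq:sep} and $|p_b-p_0|=2r$, there exists $C_0\ge1$, independent of $b$, so that
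\[
|R_c|\le W_c:=C_0w^b_c,\qquad R_c:=(p_c(k)-\lambda)^{-1},\quad c\in\Gamma .
\]
By \eqref{eq:small}, for $U$ small and $b$ large the resolvent $(L_k(u)-\lambda)^{-1}$ is the sum of its Neumann series. Its matrix
element from the mode $c$ to the mode $d$ is
\begin{equation}\label{eq:paths}
\sum_{j\ge0}(-1)^j\sum_{c=c^0,\dots,c^j=d}R_{c^0}\,\hu(c^1-c^0)\,R_{c^1}\cdots\hu(c^j-c^{j-1})\,R_{c^j}.
\end{equation}
Denote by $\MM_j(d,c)$ the inner sum with $R$ replaced by $W$ and $\hu$ replaced by $m(a):=|\hu(a)|+|\hu(-a)|$.
Let $\MM:=\sum_{j\ge0}\MM_j$. These matrices are symmetric.

{\em Step 1: a majorant.} By Lemma \ref{lem:w} there exists $\e>0$ with $\e\sum_cW_c^2\le1/32$ for all $b$. Choose a finite symmetric set
$F\subseteq\{a\in\Gamma\,|\,a_1\ne0\}$, a number $C_1$, and the ball $U$ so that for $u\in U$,
\[
\sum_{a\notin F}m(a)^2\le\e/2,\qquad\sum_{a\in F}m(a)^2\le C_1/2 .
\]
Put $\varpi:=\e+C_1\mathbf 1_F$ and $f:=m^2/\varpi$. Then $\sum_af(a)\le1$. The matrix $\big(W_c\,\varpi(c-d)\,W_d\big)$ has norm on $\ell^2(\Gamma)$ at most
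\[
\e\sum_cW_c^2+C_1\sum_{a\in F}\sup_cW_cW_{c+a}.
\]
By Lemma \ref{lem:w} this is at most $1/16$ for large $b$. For $j\ge1$, the Cauchy-Schwarz inequality gives
\[
\MM_j(d,c)^2\le W_c^2W_d^2\,f^{*j}(d-c)\sum_{c^1,\dots,c^{j-1}}\ \prod_{l=1}^j\varpi(c^l-c^{l-1})\prod_{l=1}^{j-1}W_{c^l}^2,
\]
where $f^{*j}$ is the $j$-fold convolution. For $j\ge2$ the last sum is the $(j-2)$th power of the above matrix, evaluated on two vectors of norm at
most $(\e+C_1)\|W\|_{\ell^2}$. So it is at most $C16^{-j}$, and this bound holds for $j=1$ as well. Set
\[
h:=\mathbf 1_{\{0\}}+\sum_{j\ge1}4^{-j}\big(f^{*j}\big)^{1/2}.
\]
This sequence is even, does not depend on $b$, and satisfies $\|h\|_{\ell^2}\le2$. We have shown that \eqref{eq:paths} converges absolutely.
Since $W_0=W_b=C_0$, we have also shown that
\begin{equation}\label{eq:majorant}
\MM(d,0)\le Cw^b_d\,h(d),\qquad\MM(d,b)\le Cw^b_d\,h(d-b),\qquad d\in\Gamma .
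\end{equation}

{\em Step 2: cancellation.} Let $P(k)$ be the Riesz projector of $\lambda(k,u)$ and $P(k;d,c)$ its matrix. Then
\[
\widehat\rho_k(a)=\sum_cP(k;c+a,c),\qquad\lambda(k,u)-k^2=\sum_c\big(\lambda(k,u)-k^2\big)P(k;c,c).
\]
The operators $P(k)$ and $(\lambda(k,u)-k^2)P(k)$ are obtained by integrating the resolvent over $|z|=r/2$ against $-dz/2\pi i$ and
$-z\,dz/2\pi i$, respectively. We insert \eqref{eq:paths} and integrate over the torus \eqref{eq:torus}.
If a path does not visit $0$, its term is analytic in $|z|\le r/2$ for fixed $k\in\gamma_b$. If it does not visit $b$, its term is
analytic in $k\in D_b$ for fixed $z$, by \eqref{eq:sep}. In both cases the integral vanishes.

Any other path can be cut into three pieces at a visit to $0$ and a visit to $b$. The total weight of these paths is therefore at most
\[
\MM(d,b)\,\MM(b,0)\,\MM(0,c)+\MM(d,0)\,\MM(0,b)\,\MM(b,c).
\]
The length of $\gamma_b$ is $2\pi r/n$. Hence \eqref{eq:contour} and \eqref{eq:majorant} yield
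\begin{align*}
|I_b(u)|&\le\frac Cn\,h(b)\sum_c(w^b_c)^2\,h(c)\,h(c-b),\\
\big|\widehat{X_b(u)}(a)\big|&\le\frac{C|a_1|}n\,h(b)\sum_cw^b_cw^b_{c+a}\big(h(c)h(c+a-b)+h(c-b)h(c+a)\big).
\end{align*}

{\em Step 3: summation.} In the first bound we apply the Cauchy-Schwarz inequality in $c$ and then in $b$. This gives
$\sum_bn|I_b|\le C\|h\|_{\ell^2}^3$. In the second bound we apply it in $(b,c)$ and obtain
\begin{multline*}
\Big(\sum_b\big|\widehat{X_b(u)}(a)\big|\Big)^2\\
\le C\,\Sigma(a)\sum_{b,c}h(b)^2\big(h(c)^2h(c+a-b)^2+h(c-b)^2h(c+a)^2\big).
\end{multline*}
By Lemma \ref{lem:count}, the sum over $a$ is at most $C\|h\|_{\ell^2}^6$.
\end{proof}

\section{Commutativity and periodicity of the action flows}\label{sec:periodic}
For smooth $u$, the translation invariance of $I_b$ gives $\1u,X_b(u)\2=-d_uI_b(\p_xu)=0$. By density this holds on $E$.
Hence the flow of $X_b$ preserves the norm, and trajectories that start near zero exist for all times.

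\begin{Prop}\label{prop:periodic}
Let $b,b'\in\Gamma_+$.
\begin{itemize}
\item[(i)] $\Omega(X_b,X_{b'})=0$ on $E$, and $\Omega(X_b,X_\HH)=0$ at any smooth $u\in E$.
\item[(ii)] Any trajectory of $X_b$ that starts sufficiently close to zero is $2\pi$-periodic.
\end{itemize}
\end{Prop}

\begin{proof}
Let $u$ be small. For $k$ in one of the annuli $A_b$, consider the Bloch functions
\[
\psi_k:=e^{ikx-\lambda(k,u)y}\phi_k,\qquad\psi_k^*:=e^{-ikx+\lambda(k,u)y}\phi_k^* .
\]
They satisfy $L\psi_k=0$ and $L'\psi_k^*=0$, where $L':=-\p_y-\p_x^2+u$. The computations below take place in the algebra $\W$, up to
exponential factors, so they are valid for $L^2$ potentials. One has
\begin{equation}\label{eq:conservation}
\p_y(\psi_k\psi_l^*)=\p_x\big(\psi_l^*\,\p_x\psi_k-\psi_k\,\p_x\psi_l^*\big).
\end{equation}
For $k-l\notin\Z$ let $C_{kl}$ be the unique primitive in $x$ of $\psi_k\psi_l^*$ that has the same Floquet multipliers as $\psi_k\psi_l^*$.
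By \eqref{eq:conservation}, $\p_yC_{kl}=\psi_l^*\p_x\psi_k-\psi_k\p_x\psi_l^*$. Leibniz's rule then gives
\begin{equation}\label{eq:key}
L(C_{kl}\psi_l)=-2(\p_x\rho_l)\,\psi_k,\qquad L'(\psi_l^*C_{lk})=-2(\p_x\rho_l)\,\psi_k^* .
\end{equation}

(i) The function $C_{kl}\psi_l$ has the same multipliers as $\psi_k$. Multiplying the first identity in \eqref{eq:key} by $\psi_k^*$ and
integrating over $\T^2$, we get
\begin{equation}\label{eq:commute}
\1\p_x\rho_l,\rho_k\2=0 .
\end{equation}
By continuity this also holds if $k-l\in\Z$. In view of \eqref{eq:contour}, $\Omega(X_b,X_{b'})=0$ near zero.
For smooth $u$, a direct computation gives the Lax identity
\[
[B,L]=X_\HH(u),\qquad B:=-4\p_x^3+6u\p_x+3(\p_xu)+3(\p_x^{-1}\p_yu).
\]
In this case $\psi_k$ is smooth and $X_\HH(u)\psi_k=-LB\psi_k$. Hence $\1X_\HH(u),\rho_k\2=0$, and $\Omega(X_b,X_\HH)=0$ for small smooth $u$.
Both identities extend to large $u$ by analyticity along rays.

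(ii) Let $u(t)$ be a trajectory of $X_b$ close to zero, and let a dot denote the derivative in $t$. We can choose $\phi_k$ analytic in
$k\in A_b$ and in $t$, and uniformly close to $1$. In particular $\psi_k$ has no zeros. By \eqref{eq:commute}, $\lambda(k,u(t))$ does not
depend on $t$.

In \eqref{eq:contour} the circle $\gamma_b$ can be replaced by any concentric circle in $A_b$. In the next two displays we take one that
encloses $k$ and $m$. Differentiating $L\psi_k=0$ and using \eqref{eq:key}, we find
\[
L\dot\psi_k=-X_b\,\psi_k=L\Big(-\frac1{2\pi i}\oint C_{kl}\psi_l\,dl\Big),
\]
and similarly for $\psi_m^*$. Since the eigenvalues are simple, it follows that
\begin{equation}\label{eq:evolution}
\begin{gathered}
\dot\psi_k=-\frac1{2\pi i}\oint C_{kl}\psi_l\,dl+\varkappa_k\psi_k,\qquad
\dot\psi_m^*=-\frac1{2\pi i}\oint\psi_l^*C_{lm}\,dl+\varkappa_m^*\psi_m^*,\\
\frac{d}{dt}(\psi_k\psi_m^*)=-\frac1{2\pi i}\oint\p_x(C_{kl}C_{lm})\,dl+(\varkappa_k+\varkappa_m^*)\psi_k\psi_m^* .
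\end{gathered}
\end{equation}
Here $\varkappa_k$ and $\varkappa_k^*$ are independent of $(x,y)$, analytic in $k\in A_b$, and continuous in $t$.
Taking the mean value of the last identity for $m=k$ gives $\varkappa_k^*=-\varkappa_k$. We multiply $\psi_k$ by $\exp(-\int_0^t\varkappa_k)$ and
$\psi_k^*$ by the inverse factor. After this change, \eqref{eq:evolution} holds with $\varkappa=\varkappa^*=0$.

By \eqref{eq:conservation} the mean of $\rho_k$ in $x$ does not depend on $y$, so it equals $1$. Therefore
\[
K_{kl}:=-iC_{kl}=\frac1{l-k}+\big(\text{a function analytic in }(k,l)\in A_b\times A_b\big).
\]
Fix $(x,y)$ and a concentric annulus $A'$ that is relatively compact in $A_b$. On the Banach space of bounded analytic functions on $A'$ define
\[
(\KK f)(k):=\frac1{2\pi i}\oint K_{kl}f(l)\,dl,
\]
where the contour is a concentric circle in $A'$ that encloses $k$. This is the projection onto the nonnegative Laurent powers plus an
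operator with analytic kernel. So $\KK\equiv\KK(t)$ is bounded and $C^1$ in $t$. Integration over a circle that does not enclose $k$ yields the operator
$\KK-1$. Taking the primitive in $x$ of the last identity in \eqref{eq:evolution}, we get
\[
\dot K_{km}=-i\,\frac1{2\pi i}\oint K_{kl}K_{lm}\,dl,
\]
where $l$ runs over a circle that encloses both $k$ and $m$. We multiply by $f(m)$ and integrate over a circle that encloses $k$ and lies
inside the $l$-circle. With $\psi$ denoting the function $k\mapsto\psi_k(x,y)$, we arrive at
\begin{equation}\label{eq:Riccati}
\dot\KK=-i\KK(\KK-1),\qquad\dot\psi=-i\KK\psi .
\end{equation}
Put $\mathcal N(t):=1+(e^{it}-1)\KK(0)$ and $Y(t):=\mathcal N(t)\KK(t)-e^{it}\KK(0)$. By \eqref{eq:Riccati},
\[
\dot Y=-iY(\KK-1),\qquad Y(0)=0,\qquad\frac d{dt}(\mathcal N\psi)=-iY\psi .
\]
Hence $Y\equiv0$ and $\mathcal N\psi$ is constant. Since $\mathcal N(2\pi)=\mathcal N(0)=1$, the function $\psi_k(x,y)$ is the same at $t=0$ and at $t=2\pi$.
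This holds for any $(x,y)$. As $L\psi_k=0$ and $\psi_k$ has no zeros, we conclude that $u(2\pi)=u(0)$.
\end{proof}

\section{The Birkhoff map in a neighborhood of zero}\label{sec:local}
For a bounded real sequence $\theta=(\theta_b)_{b\in\Gamma_+}$ put
\[
X_\theta:=\sum_{b\in\Gamma_+}\theta_bX_b .
\]
By Proposition \ref{prop:main} and Cauchy's estimate, any point of $E$ is the center of a complex ball on which all $X_\theta$ are analytic,
with supremum and Lipschitz constant at most $C\|\theta\|_{\ell^\infty}$. If a bounded sequence $\theta^{(j)}$ converges to $\theta$
coordinatewise, then $X_{\theta^{(j)}}\to X_\theta$ pointwise on this ball, by dominated convergence. The convergence is then uniform on compact
sets, and the differentials converge strongly.

The form $\Omega(dX_bv,w)=d^2I_b(v,w)$ is symmetric in $v$ and $w$. Differentiating $\Omega(X_b,X_{b'})=0$, we thus obtain $[X_b,X_{b'}]=0$.
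By passing to the limit we see that the fields $X_\theta$ commute with each other and with translations, and that their local flows
preserve $\Omega$, the norm, and all $I_b$. We denote the time one map of $X_\theta$ by $\varphi_\theta$.
By Proposition \ref{prop:actions}(iii), $d_0\varphi_\theta$ is the rotation $\mathcal R_\theta$ given by
\[
\widehat{\mathcal R_\theta u}(b)=e^{i\theta_b}\hu(b),\qquad b\in\Gamma_+ .
\]
Let $\G:=(\R/2\pi\Z)^{\Gamma_+}$, endowed with the product topology and the Haar probability measure $d\theta$.

\begin{Lem}\label{lem:Z}
Let $O\subseteq E$ be an open ball centered at zero, or $O=E$. Assume that any point of $O$ lies in a bounded set $K\subseteq O$ with the following two
properties. It is invariant under the flows of all $X_\theta$. The fields $X_\theta$, $\|\theta\|_{\ell^\infty}\le1$, are analytic and uniformly bounded on the
$\e$-neighborhood of $K$ in $E_c$ for some $\e>0$. Then the maps $\varphi_\theta$ define a continuous action of $\G$ on $O$, and
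\begin{equation}\label{eq:Z}
Z(u):=\int_\G d_{\varphi_\theta(u)}\varphi_{-\theta}\big(\varphi_\theta(u)\big)\,d\theta
\end{equation}
is a real analytic vector field on $O$. It is invariant under $\G$ and under translations. It satisfies $Z(u)=u+O(\|u\|^2)$, and its Lie derivative
on $\Omega$ is $\mathcal L_Z\Omega=2\Omega$.
\end{Lem}

\begin{proof}
The flows are complete on $O$, and $\varphi_{\theta+\theta'}=\varphi_\theta\circ\varphi_{\theta'}$. By Gronwall's inequality, for $\theta$ in a
bounded set the maps $\varphi_\theta$ extend to uniformly bounded analytic maps on a fixed smaller complex neighborhood of $K$.
They depend continuously on $\theta$ in the product topology.

By Proposition \ref{prop:periodic}(ii), the time $2\pi$ map of $X_b$ is the identity near zero, and so on $O$ by analyticity.
By continuity, $\varphi_\theta$ is the identity for any bounded $\theta$ with entries in $2\pi\Z$. So $\G$ acts on $O$.

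We can thus take $|\theta_b|\le\pi$ in \eqref{eq:Z}. The integrand is continuous in $\theta$. It is analytic and uniformly bounded for $u$ in a
complex neighborhood of $K$. Hence $Z$ is real analytic. The integrand is the pull-back by $\varphi_\theta$ of the radial field $\mathcal E(u):=u$.
Since $\mathcal L_{\mathcal E}\Omega=2\Omega$, and since $\varphi_\theta$ is symplectic, fixes zero, and commutes with translations, the remaining claims follow
by integration.
\end{proof}

The assumption of Lemma \ref{lem:Z} holds if $O$ is a sufficiently small ball, with $K=O$. We denote the local flow of $Z$ by $\ZZ^t$.

\begin{Prop}\label{prop:local}
There exist a ball $O_0\subseteq E$ centered at zero and a real analytic symplectic diffeomorphism $\Psi:O_0\to O_0$ that commutes with translations
and satisfies $d_0\Psi={\rm Id}$ and
\begin{equation}\label{eq:Psi}
\Psi\circ\ZZ^{-t}=e^{-t}\Psi\quad(t\ge0),\qquad I_b=I_b^0\circ\Psi,\qquad\|\Psi(u)\|=\|u\| .
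\end{equation}
\end{Prop}

\begin{proof}
On a small complex ball one has $\|\ZZ^{-t}u\|\le e^{-3t/4}\|u\|$ for $t\ge0$. Hence
\[
\Big\|\frac d{dt}\big(e^t\ZZ^{-t}u\big)\Big\|=e^t\big\|\ZZ^{-t}u-Z(\ZZ^{-t}u)\big\|\le Ce^{-t/2}\|u\|^2 .
\]
So the limit
\[
\Psi(u):=\lim_{t\to\infty}e^t\ZZ^{-t}u
\]
is uniform on this ball. It is analytic, real on real points, and of the form $u+O(\|u\|^2)$. It commutes with translations and satisfies the first
identity in \eqref{eq:Psi}. Since $\mathcal L_Z\Omega=2\Omega$, each map $e^t\ZZ^{-t}$ is symplectic, and hence so is $\Psi$.
The invariance of $Z$ gives
\[
\Psi(\varphi_\theta u)=\lim_{t\to\infty}e^t\varphi_\theta(\ZZ^{-t}u)=\mathcal R_\theta\Psi(u).
\]
Thus $d\Psi$ maps $X_b$ to the Hamiltonian vector field of $I_b^0$. As $\Psi$ is symplectic, $dI_b=d(I_b^0\circ\Psi)$, which proves the second identity.

For smooth $u$, differentiation of the translation symmetry gives $\p_x\Psi(u)=d_u\Psi(\p_xu)$. Hence for any $v\in E$,
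\[
\1\Psi(u),d_u\Psi(v)\2=\Omega\big(d_u\Psi(\p_xu),d_u\Psi(v)\big)=\Omega(\p_xu,v)=\1u,v\2 .
\]
By density the outer identity holds for all small $u$, and therefore $\|\Psi(u)\|=\|u\|$. By the inverse function theorem, $\Psi$ is
then a diffeomorphism of any sufficiently small ball centered at zero.
\end{proof}

\section{Proof of Theorem \ref{th:Phi} and Theorem \ref{th:flow}}\label{sec:proofs}
The local normal form implies a global trace formula.

\begin{Lem}\label{lem:proper}
For any $u\in E$,
\begin{equation}\label{eq:trace}
\|u\|^2=2\sum_{b\in\Gamma_+}b_1I_b(u).
\end{equation}
If $\beta_b\ge0$ and $\sum_bb_1\beta_b<\infty$, then the set $\{u\in E\,|\,I_b(u)\le\beta_b\ \forall b\}$ is compact.
\end{Lem}

\begin{proof}
By \eqref{eq:Psi}, formula \eqref{eq:trace} holds near zero. By Proposition \ref{prop:main} both sides are real analytic on $E$, so it holds everywhere.
A sequence in the given set is therefore bounded, and a subsequence $u_l$ converges weakly to some $u$.
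By Proposition \ref{prop:actions}(i), $I_b(u_l)\to I_b(u)$ for any $b$. Dominated convergence in \eqref{eq:trace} gives $\|u_l\|\to\|u\|$,
so $u_l\to u$ in $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Phi}]
By Lemma \ref{lem:proper} each set $\Tor(u)$ is compact. The local flows of the fields $X_\theta$ preserve it, so they are complete.
By Proposition \ref{prop:main} and compactness, the assumption of Lemma \ref{lem:Z} holds with $O=E$ and $K=\Tor(u)$.
Thus $Z$ is a real analytic vector field on all of $E$.

By \eqref{eq:Psi}, the identity $dI_b(Z)=2I_b$ holds near zero, and hence on $E$. Along a trajectory of $Z$ we therefore have
\[
I_b(\ZZ^tu)=e^{2t}I_b(u),\qquad\|\ZZ^tu\|=e^t\|u\| .
\]
By Lemma \ref{lem:proper} the trajectory stays in a compact set on any bounded time interval. So $Z$ is complete, and $\ZZ^{-t}$ is a
real analytic diffeomorphism of $e^tO_0$ onto $O_0$. Consequently
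\[
e^t\,\Psi\circ\ZZ^{-t}:e^tO_0\to e^tO_0,\qquad t\ge0,
\]
is a real analytic symplectic diffeomorphism. By \eqref{eq:Psi} these maps extend one another. They define a real analytic symplectic
diffeomorphism $\Psi:E\to E$ that commutes with translations and satisfies \eqref{eq:Psi} on $E$. We set
\[
\zeta_b(u):=\frac{\widehat{\Psi(u)}(b)}{\sqrt{b_1}},\qquad b\in\Gamma_+ .
\]
This proves (ii), (iii), and the case $s=0$ of (i). For $s>0$, item (i) follows from Lemma \ref{lem:regularity} applied to $\Psi$ and $\Psi^{-1}$.

The Hamiltonian $\HH$ is real analytic on $H^1_{r,0}$, so $\widetilde\HH:=\HH\circ\Phi^{-1}$ is real analytic on $\h^1$. In the coordinates $\zeta$,
the field $X_b$ generates the rotation of $\zeta_b$. By Proposition \ref{prop:periodic}(i), the derivative of $\widetilde\HH$ along this rotation
vanishes on the dense set $\bigcap_s\h^s$, and hence on $\h^1$. By continuity $\widetilde\HH$ is invariant under $\G$. This proves (iv).
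\end{proof}

\begin{proof}[Proof of Theorem \ref{th:flow}]
(i) By Theorem \ref{th:Phi}(iv), on $\h^1$ we have $\p\widetilde\HH/\p\overline\zeta_b=\omega_b\zeta_b$. Here $\omega_b$ is a real valued continuous function
on $\{\zeta_b\ne0\}$ that depends only on the actions, and the right hand side is read as zero if $\zeta_b=0$.
A solution with values in $H^3_{r,0}$ is a $C^1$ curve in $E$. By Theorem \ref{th:Phi}(ii) it satisfies $\dot\zeta_b=i\omega_b\zeta_b$, and hence
\eqref{eq:linear}. Conversely, for finite gap data, formula \eqref{eq:linear} defines a smooth curve in every $H^s_{r,0}$ that solves \eqref{eq:KP}.

Now let $u\in E$ and $S:=\{b\,|\,\zeta_b(u)\ne0\}$. Let $u_l$ be finite gap potentials with $u_l\to u$ in $E$.
We claim that for $b\in S$ the frequencies $\omega_b(u_l)$ converge. Since two such sequences can be interlaced, the limit then depends only on $u$.

By Theorem \ref{th:Phi} the union of the tori $\Tor(u_l)$ is relatively compact in $E$. The field $X_\HH$ is continuous from $E$ to $H^{-3}$.
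Hence the solutions $\Sf^tu_l$ are uniformly Lipschitz in $t$ with values in $H^{-3}$, and by compactness they are equicontinuous with values in $E$.
By \eqref{eq:linear}, the sequence $\omega_b(u_l)$ is bounded for each $b\in S$.

Let $\omega=(\omega_b)_{b\in S}$ be the coordinatewise limit of a subsequence, and put $\omega_b:=0$ for $b\notin S$. For any $\theta\in\G$, the solutions with initial data
$\varphi_\theta u_l$ converge along this subsequence to $t\mapsto\varphi_{\theta+t\omega}u$, locally uniformly with values in $E$.
So this curve solves \eqref{eq:KP} in the sense of distributions. For $a\in\Gamma$, let $f_a(\theta)$ and $h_a(\theta)$ be the $a$th Fourier coefficients of
$\varphi_\theta u$ and of $X_\HH(\varphi_\theta u)$. These are continuous functions on $\G$, and
\[
f_a(\theta+t\omega)-f_a(\theta)=\int_0^th_a(\theta+t'\omega)\,dt' .
\]
The characters of $\G$ are $e^{i\chi\cdot\theta}$ with $\chi$ a finitely supported integer sequence. Taking Fourier coefficients on $\G$, we get
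\[
i(\chi\cdot\omega)\,\widehat f_a(\chi)=\widehat h_a(\chi).
\]
Neither $f_a$ nor $h_a$ depends on the subsequence. If $\omega'$ is another limit, it follows that $f_a(\cdot+t\omega)$ and $f_a(\cdot+t\omega')$ have the same
Fourier coefficients. Hence $\varphi_{t\omega}u=\varphi_{t\omega'}u$ for all $t$, and so $\omega=\omega'$. This proves the claim.

Thus $\omega_b$ extends from the finite gap potentials to a continuous function of the actions on $\{u\in E\,|\,\zeta_b(u)\ne0\}$.
By continuity it agrees on $H^1_{r,0}$ with the function defined above. We define $\Sf^t$ on $E$ by \eqref{eq:linear}.
Each coordinate in \eqref{eq:linear} is continuous in $(t,u)$, and its modulus is $|\zeta_b(u)|$. So the flow is continuous on $\R\times H^s_{r,0}$.
We have seen that its trajectories are distributional solutions. The extension is unique since finite gap potentials are dense.

(ii) The curve $t\mapsto(e^{it\omega_b}\zeta_b(u))_b$ is a uniform limit in $\h^s$ of trigonometric polynomials, so it is almost periodic.
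It lies on the compact set $\Phi(\Tor(u))$, on which $\Phi^{-1}$ is uniformly continuous with values in $H^s_{r,0}$. This gives (ii).

(iii) For any $v$ and $t$ there exists $\theta\in\G$ with $\Sf^tv=\varphi_\theta v$. The action of $\G$ on $H^s_{r,0}$ is jointly continuous and $\G$ is compact.
Hence $\sup_{\theta}\|\varphi_\theta v-\varphi_\theta u\|_s\to0$ as $v\to u$ in $H^s_{r,0}$. Since $\varphi_\theta u\in\Tor(u)$, the claim follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:cnoidal}]
Since $u$ does not depend on $y$, Theorem \ref{th:Phi}(iii) gives $\zeta_b(u)=0$ for $b_2\ne0$. Let $b=(n,0)$.
Modulo $i\nu\Z$, the eigenvalues of $L_k(u)$ are the eigenvalues of the Hill operator $-\p_x^2+u$ with quasi-momentum $k$.
For $k=-n/2$ they are real, and $\lambda_n,\lambda_{n+1}$ are the endpoints of the $n$th spectral gap of this operator.
The same holds for $tu$, so that $\Delta_n(-n/2,tu)\ge1$ for $0\le t\le1$. Hence $\eta=0$ belongs to $G_b(u)$.

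If $I_b(u)>0$, then $G_b(u)$ contains arbitrarily small $\eta\ne0$. For these $\eta$ the multipliers $\mu_n,\mu_{n+1}$ are real, so the two Hill
eigenvalues near the $n$th gap are real. A real energy with a nonreal quasi-momentum lies outside the spectrum of the Hill operator on $\R$.
Thus its $n$th gap is open. A cnoidal wave is a Lam\'e potential, for which exactly one bounded gap is open. So $u$ has exactly one nonzero action.
By Theorem \ref{th:Phi}(iii), $\Tor(u)=\{u(\cdot+x_0)\,|\,x_0\in\R\}$, and the corollary follows from Theorem \ref{th:flow}(iii).
\end{proof}

\appendix

\section{Translation symmetry and regularity}\label{app:regularity}
In this appendix we show that analyticity in $L^2$, combined with translation symmetry, implies analyticity in all Sobolev spaces of positive order.

\begin{Lem}\label{lem:regularity}
Let $F:E\to E$ be real analytic and commute with translations. Then for any $s>0$, $F$ restricts to a real analytic map $H^s_{r,0}\to H^s_{r,0}$.
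\end{Lem}

\begin{proof}
For $z\in\C^2$ let $\sh_z$ be the Fourier multiplier $e^{ib\cdot z}$. Let $\Pi_j$ be the projection onto the frequencies $|b|\le2^j$, and let
$Q_j:=\Pi_j-\Pi_{j-1}$. Fix $u_0\in H^s_{r,0}$. By the symmetry of $F$, there exists $\e>0$ so that $F$ extends to the complex balls of radius $\e$ around the
translates of $u_0$. The extension is analytic, uniformly bounded, uniformly Lipschitz on each ball, and commutes with real translations.

For $|\im z|\le\kappa2^{-j}$ and $j'\le j$ one has $\|(\sh_z-\sh_{\re z})\Pi_{j'}u\|\le(e^\kappa-1)\|u\|$.
We can therefore choose $\kappa>0$, $j_0$, and a ball $U\subseteq E_c$ centered at $u_0$ so that
\[
\|\sh_z\Pi_{j'}u-\sh_{\re z}u_0\|<\e\qquad\text{for }\ u\in U,\quad j_0\le j'\le j,\quad|\im z|\le\kappa2^{-j}.
\]
For $j>j_0$ put $f_j:=F(\Pi_ju)-F(\Pi_{j-1}u)$. The map
\[
z\mapsto F(\sh_z\Pi_ju)-F(\sh_z\Pi_{j-1}u)
\]
is analytic for $|\im z|\le\kappa2^{-j}$, is bounded by $C\|Q_ju\|$, and equals $\sh_zf_j$ for real $z$. Comparing Fourier coefficients and taking $z$
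purely imaginary along the two coordinate axes, we get
\[
\|Q_lf_j\|\le C\exp\big(-\kappa2^{l-j-2}\big)\|Q_ju\| .
\]
The same argument shows that $F(\Pi_{j_0}u)$ is bounded in $H^s$, uniformly in $u\in U$.
For $s>0$ the sequence $2^{ms}\exp(-\kappa2^{m-2})$, $m\in\Z$, is summable. Since $F(u)=F(\Pi_{j_0}u)+\sum_{j>j_0}f_j$ in $E_c$,
Young's inequality gives
\[
\|F(u)\|_s\le C(1+\|u\|_s),\qquad u\in U\cap H^s .
\]
Thus $F$ is bounded with values in $H^s$ on a complex $H^s$ neighborhood of $u_0$. Its Fourier coefficients are analytic there, and the lemma follows.
\end{proof}

\end{document}
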